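\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{discussion}[equation]{Discussion}
\newtheorem{construction}[equation]{Construction}
\newtheorem{remark}[equation]{Remark}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\aH}{\widehat{\mathcal{H}}}
\newcommand{\bd}{\mathbf{d}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Proj}{Proj}

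\begin{document}
\title{The cone of Betti tables over a Veronese ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, in every bounded range of degrees, the cone of Betti tables of all finitely generated graded modules over three kinds of rings: Veronese subrings of polynomial rings, complete intersections of quadrics, and sufficiently divisible Veronese subrings of the coordinate ring of any arithmetically Cohen--Macaulay variety whose canonical sheaf is globally generated or has no sections. The extremal rays come from pure resolutions, and each table decomposes uniquely along a chain.
\end{abstract}

\maketitle

\section{Introduction}

Over a polynomial ring, every Betti table is a positive combination of Betti tables of pure resolutions. This was conjectured for Cohen--Macaulay modules by M.~Boij and J.~S\"oderberg \cite{BS1}, proved by D.~Eisenbud and F.-O.~Schreyer \cite{ES}, and extended to all modules in \cite{BS2}. It remains true for modules of finite projective dimension over any Cohen--Macaulay standard graded ring \cite{EE,IMW}.

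For infinite resolutions, the published descriptions mostly concern rings of dimension at most one \cite{BBEG,Gib,GS,AK}. In dimension two, M.~Kummini and S.~Sam \cite{KS} treated Cohen--Macaulay modules over a rational normal curve, and explained why their method stops at the Veronese surface. Sam and K.~VandeBogert \cite{SV} built pure resolutions over quadrics of odd rank in characteristic zero, and left open their existence over general Veronese rings. Recently H.~Ananthnarayan, O.~Javadekar and R.~Kumar \cite{AJK} described the cone of maximal Cohen--Macaulay modules over rings of minimal multiplicity. They also found strong obstructions to writing every Betti table as a \emph{finite} sum of pure tables. For example, this is impossible over $\kk[x,y,z]/(x^2,y^2,z^2)$.

We show that, for a large class of rings, the whole theory survives once one looks at the Betti numbers $\beta_{i,j}$ with $j\le N$, for $N$ arbitrary. Theorem~\ref{thm:main} says that these truncated tables span a cone whose extremal rays come from finite length modules with pure resolutions, and that each table has a unique decomposition along a chain. The pure tables are explicit minors in the Hilbert function. In particular, pure resolutions generate a dense subcone of the full cone of Betti tables. The theorem holds over any field and in any dimension, for:
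\begin{itemize}
\item all Veronese subrings of polynomial rings, of complete intersections of quadrics, and of proper intersections of varieties of minimal degree;
\item the Veronese subrings of any complete intersection, beyond an explicit bound;
\item sufficiently divisible Veronese subrings of the coordinate ring of any arithmetically Cohen--Macaulay variety $X$ such that $\omega_X$ is globally generated or has no sections.
\end{itemize}
The last class includes suitable embeddings of all smooth projective curves, projective toric varieties and K3 surfaces, and of all complex Fano manifolds. The condition on $\omega_X$ is necessary (Remark~\ref{rem:sharp}).

A single family of complexes supplies both the pure resolutions and the inequalities. We construct it in \S\ref{sec:pure} from affine Hecke algebras and carry it to high Veronese subrings in \S\ref{sec:high}. Its shape is that of the complexes of Eisenbud, Fl\o ystad and Weyman \cite{EFW}, who also treated $\ZZ/2$-graded symmetric algebras. The link with total positivity is taken from \cite{SV}, and the form of the inequalities from \cite{ES,EE}. We work out a case in \S\ref{sec:example}.

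\section{Preliminaries}

Rings are standard graded over a field $\kk$, and their modules are finitely generated and graded. For a ring $R$ we put $h_j=\dim_\kk R_j$ and $R^{(g)}=\bigoplus_jR_{gj}$.

\begin{definition}
Let $\BB(R)$ be the rational cone generated by the Betti tables $\beta(M)=(\dim_\kk\Tor_i^R(M,\kk)_j)_{i,j}$. For $N\in\ZZ$, let $\beta^{\le N}(M)$ be the part of $\beta(M)$ with $j\le N$. These \textbf{truncated tables} generate a cone $\BB^{\le N}(R)$. A minimal free resolution is \textbf{pure} if each of its terms is generated in one degree.
\end{definition}

For sets of integers $U=\{u_1<\dots<u_K\}$ and $Z=\{z_1<\dots<z_K\}$, put
\[
\Delta(U;Z)=\det(h_{z_b-u_a})_{1\le a,b\le K}.
\]

\begin{definition}
Let $D=\{d_0<\dots<d_K\}$ and $Z=\{z_1<\dots<z_K\}$, and set $z_0=-\infty$, $z_{K+1}=\infty$. A \textbf{Laplace complex} of type $(D;Z)$ is a complex $F_K\to\dots\to F_0$ of free $R$-modules such that
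\begin{enumerate}
\item $F_i=R(-d_i)^{t\Delta(D\setminus d_i;Z)}$, for a rational number $t>0$ independent of $i$;
\item $\HH_i(F)_j=0$ unless $z_i<j<z_{i+1}$.
\end{enumerate}
We say that $R$ \textbf{has Laplace complexes} if they exist for all types.
\end{definition}

The name reflects the Laplace expansion of a determinant, which shows that the homology of $F$ in a degree $j\notin Z$ has dimension $t\Delta(D;Z\cup j)$.

\begin{lemma}\label{lem:transfer}
The ring $R$ has Laplace complexes in each of the following cases.
\begin{enumerate}
\item $R$ is a Veronese subring of a ring that has them.
\item $R\otimes_\kk\kk'$ has them for some field extension $\kk'$.
\item A ring $R'$ has them, and some nonzero $R\otimes_\kk R'$-module $P$ is free and generated in degree $0$ over each of $R$ and $R'$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), keep the degrees divisible by $g$ in a complex of type $(gD;gZ)$. For (c), note that $R$ and $R'$ have the same Hilbert function, and apply $P\otimes_{R'}-$. For (b), the complex is defined over a finitely generated $\kk$-subalgebra of $\kk'$. By generic freeness, after inverting an element the cokernels of the differentials are free over this subalgebra. The rank of each differential in each degree is then unchanged at a closed point. The residue field there is finite over $\kk$, so we may restrict scalars.
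\end{proof}

By (b), when constructing Laplace complexes we may, and will, assume that $\kk$ is algebraically closed and contains an element $q\ne0$ that is not a root of unity.

\begin{discussion}[Affine Hecke algebras]\label{disc:hecke}
Let $\aH_\ell$ be the affine Hecke algebra of $\mathrm{GL}_\ell$, with generators $T_i$, $X_i^{\pm1}$ and conventions $(T_i-q)(T_i+1)=0$, $T_iX_iT_i=qX_{i+1}$. The $T_i$ generate a semisimple subalgebra $\cH_\ell$. We use finite dimensional modules $M$ on which the $X_i$ have eigenvalues in $q^\ZZ$, and call $\ell$ the \textbf{size} of $M$. A \textbf{word} of $M$ is a sequence $(c_1,\dots,c_\ell)$ such that $(q^{c_1},\dots,q^{c_\ell})$ is a simultaneous eigenvalue of the $X_i$. Let $e_cM$ be the generalized $q^c$-eigenspace of $X_1$, a module of size $\ell-1$. The functor $e_c$ is exact. We need the following standard facts; see \cite{GV,Ram}, and \cite{Kle} for the parallel degenerate case.

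(H1) The induction product $M\times M'=\bigoplus_xT_x\otimes(M\boxtimes M')$, where $x$ runs over the shuffles, is exact and associative. It restricts to the induction product of the algebras $\cH_\ell$, and
\[
\Hom(M'',M\times M')=\Hom(\Res M'',M'\boxtimes M).
\]

(H2) (Mackey.) Restrict $M\times M'$ by splitting off the last $\alpha$ places. The result is filtered by the number $k$ of positions of $M$ that $x$ sends to those places. The subquotients are induced from the restrictions of $M$ and $M'$ that split off their last $k$ and $\alpha-k$ places. The words of $M\times M'$ are the shuffles of those of $M$ and $M'$, and there is a natural exact sequence
\[
0\to (e_cM)\times M'\to e_c(M\times M')\to M\times e_cM'\to0.
\]

(H3) The set of words of a module is closed under exchanging adjacent letters that differ by at least $2$. If a word contains $c,c-1,c$ consecutively, then replacing these by one of $c,c,c-1$ or $c-1,c,c$ gives another word. (This is the Serre relation.)

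(H4) Let $U,Z$ be strictly increasing with $u_r\le z_r$ for all $r$. Consider the skew diagram whose $r$th row from the bottom has contents $u_r,\dots,z_r-1$. There is a simple module $L(U;Z)$ whose words are the content sequences of the standard tableaux of this shape. Over $\cH_\ell$ it is the skew Specht module. Its restrictions to two blocks are the sums
\[
\bigoplus_YL(U;Y)\boxtimes L(Y;Z)
\]
over the $Y$ giving the correct sizes. For all other $U,Z$ we put $L(U;Z)=0$. Thus $e_cL(U;Z)=0$ if $c\notin U$, and $e_{u_r}L(U;Z)$ is obtained by raising $u_r$ by one.

We write $[a,b)$ for the one-row module $L(a;b)$. There are associative surjections $\mu\colon[a,b)\times[b,c)\to[a,c)$.
\end{discussion}

\section{Pure resolutions}\label{sec:pure}

Fix $N$ and put $Z_k=\{N-k+1,\dots,N\}$. Write the Hilbert series of $R$ as $f(t)/(1-t)^n$, where $n=\dim R$, and let $s=\deg f$.

\begin{definition}
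A \textbf{degree sequence} is a sequence $\bd=(d_0<\dots<d_K)$ with $d_K\le N$. Its \textbf{pure table} $\pi(\bd)$ has the entry
\[
\pi_i(\bd)=\Delta(\bd\setminus d_i;Z_K)
\]
in position $(i,d_i)$, and zeros elsewhere. Let $\gamma_i=N-d_i-(K-i)$ be the number of integers in $(d_i,N]$ missing from $\bd$. We call $\bd$ \textbf{admissible} if $K\le n$ or $\gamma_n<s$. We write $\bd'\le\bd$ if $K'\ge K$ and $d'_i\le d_i$ for $i\le K$.
\end{definition}

If $\pi(\bd)\ne0$, then by Cramer's rule it spans the solutions of
\begin{equation}\label{eq:HK}
\sum_{i=0}^K(-1)^i\beta_{i,d_i}h_{z-d_i}=0\qquad(z\in Z_K).
\end{equation}

\begin{proposition}\label{prop:pure}
Suppose that $R$ has Laplace complexes.
\begin{enumerate}
\item Let $U=\{u_1<\dots<u_k\le N\}$. Then $\Delta(U;Z_k)\ge0$. Equality holds if and only if $k>n$ and more than $s$ integers in $(u_{n+1},N]$ are missing from $U$.
\item If $\bd$ is admissible, then all $\pi_i(\bd)$ are positive. Otherwise $\pi(\bd)=0$ when $\gamma_{n+1}>s$, and $\pi(\bd)$ is a positive multiple of $\pi(d_0,\dots,d_n)$ when $\gamma_{n+1}\le s$.
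\item If $\pi(\bd)\ne0$, there is a module $M$ with a pure resolution such that $M_j=0$ for $j>N-K$ and $\beta^{\le N}(M)$ is a positive multiple of $\pi(\bd)$.
\end{enumerate}
\end{proposition}

\begin{proof}
All minors $\Delta(U;Z)$ are nonnegative, being positive multiples of ranks. The generating function of a sequence with this property has only negative zeros \cite{ASW}, so $f(t)=\prod_{i=1}^s(1+b_it)$ with $b_i>0$. Let $\lambda_r$ count the integers in $(u_r,N]$ missing from $U$. Then $\Delta(U;Z_k)$ is the Jacobi--Trudi determinant for the hook Schur function $s_\lambda(1^n/b_1,\dots,b_s)$. This vanishes exactly when $\lambda_{n+1}>s$ \cite{BR}, which proves (a). When $K>n$ and $U=\bd\setminus d_i$, the number $\lambda_{n+1}$ is $\gamma_{n+1}$ for $i\le n$ and $\gamma_n+1$ for $i>n$. Together with \eqref{eq:HK}, this gives (b).

For (c), let $F$ have type $(\bd;Z_K)$ and put $M=\HH_0(F)/\HH_0(F)_{>N}$. Then $M$ vanishes above degree $N-K$. In degrees at most $N$, the complex $F$ is minimal and resolves $M$. Taking $\bd=(0,1,\dots,N)$ for all $N\ge0$ shows that $R$ is Koszul. Hence, for any $\bd$, the space $\Tor_i^R(M,\kk)$ lies in degrees at most $N-K+i$. For $i\le K$ it is therefore concentrated in degree $d_i$. For $i>K$, minimality forces it to lie in degree exactly $N-K+i$.
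\end{proof}

We now construct Laplace complexes, beginning with a version that involves no ring. Fix $(D;Z)$ and put $L_i=L(D\setminus d_i;Z)$. By (H1) and (H4), if $L_{i-1}\ne0$ there is a nonzero map
\[
\iota_i\colon L_i\to L_{i-1}\times[d_{i-1},d_i),
\]
unique up to scalar. It is injective because $L_i$ is simple. If $L_{i-1}=0$, put $\iota_i=0$. Define
\[
\FF_{i,j}=L_i\times[d_i,j),\qquad \partial_i=(1\times\mu)(\iota_i\times1)\colon\FF_{i,j}\to\FF_{i-1,j}.
\]
The maps $\partial_i$ commute with the right action $\FF_{i,j}\times[j,j')\to\FF_{i,j'}$ given by $\mu$. The next statement is a parabolic relative of the resolutions in \cite{Zel,OR,LM}. We give a direct proof, valid in all characteristics.

\begin{proposition}\label{prop:universal}
For each $j$, $\FF_{\bullet,j}$ is a complex, and $\HH_i(\FF_{\bullet,j})=0$ unless $z_i<j<z_{i+1}$.
\end{proposition}

\begin{proof}
The map $\partial_{i-1}\partial_i$ is determined by a map $L_i\to L_{i-2}\times[d_{i-2},d_i)$. By (H1) and (H4), a nonzero such map would make $L(D\setminus d_i;D\setminus d_{i-2})$ isomorphic to $[d_{i-2},d_i)$. But in all words of the former, $d_{i-1}$ precedes $d_{i-1}-1$. So $\partial^2=0$.

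The terms of $\FF_{\bullet,j}$ have a common size, and we use induction on it. In size $0$, a nonzero term $\FF_{i,j}$ requires $D\setminus d_i=Z$ and $j=d_i$, so $z_i<j<z_{i+1}$. A module of positive size is zero if every $e_c$ kills it. It therefore suffices to prove the assertion for each $e_c\FF_{\bullet,j}$. This complex is zero unless $c=d_r$ for some $r$. In that case let $D'$ be obtained from $D$ by raising $d_r$ by one, and use primes for the objects attached to $D'$.

The right action passes to $e_c\FF$ through the first map in the sequence of (H2). By that sequence, $e_c\FF_{i,j}=0$ for $j<d_i'$, and $e_c\FF_{i,d_i'}=L_i'$. Moreover, the action induces isomorphisms
\[
L_i'\times[d_i',j)\to e_c\FF_{i,j}.
\]
This is immediate for $i\ne r$. For $i=r$, the source equals $e_c(L_r\times[c,c+1)\times[c+1,j))$, so the map is a surjection between spaces of equal dimension. Thus $e_c\partial_i$ is determined by its value in degree $d_i'$, which is a map
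\[
\kappa_i\colon L_i'\to L_{i-1}'\times[d_{i-1}',d_i').
\]
For $i\ne r$ we have $\kappa_i=e_c\iota_i$, and this is injective if $L'_{i-1}\ne0$.

If $d_r+1=d_{r+1}$, then only $L_r'$ and $L_{r+1}'$ can be nonzero, and $\kappa_{r+1}$ is an isomorphism between them. So $e_c\FF$ is exact.

Otherwise $D'$ is strictly increasing. We claim that $\kappa_i\ne0$ whenever $L_{i-1}'\ne0$. By the uniqueness of $\iota'_i$, this gives $e_c\FF\cong\FF'$ and completes the induction. Only $i=r$ remains to be checked.

Put $a=d_{r-1}$, and let $J$ be the kernel of $\partial_r$ on $L_r\times[c,c+1)$. Since $L'_{r-1}\ne0$, the module $L_r$ has a word starting with $a,a+1,\dots,c$. If $\kappa_r=0$, then $J$ has a word starting with $c,a,a+1,\dots,c$. By (H3), it then has a word starting with
\[
a,\dots,c-2,c,c,c-1\qquad\text{or}\qquad a,\dots,c-2,c-1,c,c.
\]
The first is impossible, since no word of $L_r$ starts with $a,\dots,c-2,c$. For the second, note that $J$ embeds in $L_{r-1}\times J'$, where $J'$ is the kernel of $[a,c)\times[c,c+1)\to[a,c+1)$. No word of $L_{r-1}$ starts with a letter in $\{a,\dots,c-1\}$, and in every word of $J'$ the letter $c$ precedes $c-1$. So no word of $J$ starts with $a,\dots,c-1$, a contradiction.
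\end{proof}

\begin{construction}\label{con:phi}
Let $V=V_1\oplus\dots\oplus V_p$, where each $V_a$ is declared even or odd, and the even summands are lines. Define an operator $\sigma$ on $V\otimes V$ as follows. On $V_a\otimes V_a$ it is the scalar $q$ if $V_a$ is even, and $-1$ if $V_a$ is odd. For $v\in V_a$, $w\in V_b$ and $a<b$, put
\[
\sigma(v\otimes w)=q\,w\otimes v,\qquad \sigma(w\otimes v)=v\otimes w+(q-1)\,w\otimes v.
\]
This is a Hecke symmetry in the sense of \cite{Gur}. Indeed, after rescaling, these are the formulas for modules induced from characters of Young subalgebras. So $V^{\otimes\ell}$ is a right $\cH_\ell$-module.

The functor $\Phi(M)=V^{\otimes\ell}\otimes_{\cH_\ell}M$ is exact and sends $\times$ to $\otimes$. It sends $[a,b)$ to the degree $b-a$ part of the quotient of the tensor algebra by the image of $\sigma-q$, and it sends $\mu$ to multiplication. This quotient is the commutative ring
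\begin{equation}\label{eq:model}
\bigotimes_{V_a\text{ even}}\operatorname{Sym}(V_a)\ \otimes\bigotimes_{V_a\text{ odd}}\operatorname{Sym}(V_a)/(V_a)^2 .
\end{equation}
The Jacobi--Trudi identity gives $\dim\Phi(L(U;Z))=\Delta(U;Z)$. By Proposition~\ref{prop:universal}, $\bigoplus_j\Phi(\FF_{\bullet,j})$ is a Laplace complex over \eqref{eq:model}.
\end{construction}

A Cohen--Macaulay ring has \textbf{minimal multiplicity} if its Hilbert series is $(1+bt)/(1-t)^n$ for some $b\ge0$. Polynomial rings and quadric hypersurfaces are examples.

\begin{proposition}\label{prop:familyA}
Let $Q$ be a tensor product of Cohen--Macaulay rings of minimal multiplicity, and let $\mathbf y$ be a $Q$-regular sequence of linear forms. Then $Q/(\mathbf y)$ has Laplace complexes.
\end{proposition}

\begin{proof}
Consider one factor $Q_a$, with invariants $n$ and $b\ge1$. Let $B_a=\kk\oplus V_a$ be its reduction modulo a linear system of parameters. The ring $Q_a$ is Koszul, since $B_a$ is. So $U_a=(\Omega^{n+1}\kk)(n+1)$ is a nonzero maximal Cohen--Macaulay module generated in degree $0$. As $\Omega^n\kk$ is also maximal Cohen--Macaulay, $U_a\otimes B_a$ embeds in $V_a$ times a free $B_a$-module, and is killed by $V_a$. Thus $U_a$ has Hilbert series $r_a/(1-t)^n$ for some $r_a$.

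Applying the horseshoe lemma to $0\to\kk(-1)^b\to B_a\to\kk\to0$ gives
\[
0\to U_a(-1)^b\to P_a\to U_a\to0 .
\]
Here $P_a$ is free because $B_a$ has projective dimension $n$, and Hilbert series show that $P_a\cong Q_a^{r_a}$. Let the $b$ basis vectors of $V_a$ act on $P_a$ by projecting to $U_a$ and including into the $b$ summands on the left. Then $P_a$ is a $Q_a\otimes B_a$-module with $P_a/V_aP_a=U_a$. For a polynomial factor, take $B_a=\kk$ and $P_a=U_a=Q_a$.

Let $P,U,B$ be the tensor products over $a$, and put $r=\dim P_0$. Extend $\mathbf y$ to a linear system of parameters $\mathbf y,\mathbf x$ of $Q$. Then $U$ is free over $\kk[\mathbf y,\mathbf x]$ on $r$ generators of degree $0$. Hence $P$ is generated over $\kk[\mathbf y,\mathbf x]\otimes B$ by $r$ elements of degree $0$, and Hilbert series show that it is free. So $P/\mathbf yP$ is free and generated in degree $0$ over both $Q/(\mathbf y)$ and $\kk[\mathbf x]\otimes B$. The latter ring has the form \eqref{eq:model}, and Lemma~\ref{lem:transfer}(c) applies.
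\end{proof}

\section{High Veronese subrings}\label{sec:high}

The \textbf{density} of a subspace is its dimension divided by that of the ambient space. We use the same term for subsets of a finite set.

\begin{definition}
Let $B=B_0\oplus\dots\oplus B_s$ be an Artinian ring with $b_a=\dim B_a>0$. We say that $B$ satisfies \textbf{(LM)} if $(b_a)$ is log-concave and, for every $a<s$ and every subspace $E\subseteq B_a$, the density of $B_1E$ in $B_{a+1}$ is at least that of $E$.
\end{definition}

This is a linear version of the hypothesis of Harper's product theorem for posets \cite{Har}. We first show that it produces Laplace complexes, and then verify it.

\begin{lemma}\label{lem:lefschetz}
Suppose that $B$ satisfies (LM). For some $t\ge1$ there are vector spaces $W_u$ of dimension $tb_u$, for $0\le u\le s$, and elements $\theta_u\in\Hom(W_u,W_{u-1})\otimes B_1$ with the following property. The induced operator $\theta$ on $\bigoplus_uW_u\otimes B$ gives isomorphisms
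\[
\theta^{u-a}\colon W_u\otimes B_a\to W_a\otimes B_u\qquad(0\le a<u\le s).
\]
\end{lemma}

\begin{proof}
We use the following theorem on noncommutative rank (see \cite{IQS}). Let $\mathcal L$ be a space of square matrices such that $\dim\mathcal LE\ge\dim E$ for every subspace $E$. Then $\mathcal L\otimes\operatorname{Mat}_t(\kk)$ contains an invertible matrix for some $t$, and hence for all multiples of $t$.

The required conditions are open in $\theta$, so it suffices to treat one pair $(a,u)$. Put $k=u-a$, start with $t=1$, and let $C_i=W_{u-i}\otimes B_{a+i}$ and $c_i=\dim C_i$. Log-concavity gives $c_i\ge c_0=c_k$. Let $\mathcal L$ consist of the maps $\bigoplus_{i<k}C_i\to\bigoplus_{i>0}C_i$ whose components are
\[
\theta_{u-i}\colon C_i\to C_{i+1}\quad(0\le i<k),\qquad g_i\otimes1\colon C_i\to C_i\quad(0<i<k),
\]
with $\theta_{u-i}$ and $g_i\in\operatorname{End}(W_{u-i})$ arbitrary.

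Given $E$, let $E_i\subseteq B_{a+i}$ be the smallest subspace such that $E$ projects into $W_{u-i}\otimes E_i$, and put $E_k=0$. Let $\delta_i$ be the density of $E_i$. Then $\mathcal LE=\bigoplus_{i>0}W_{u-i}\otimes(E_i+B_1E_{i-1})$. By (LM),
\[
\dim\mathcal LE-\dim E\ \ge\ \sum_{i=1}^kc_i\max(\delta_{i-1}-\delta_i,0)-c_0\delta_0\ \ge\ 0.
\]
So for suitable $t$ a general such map is invertible, and so are its $g_i$. Block elimination shows that $\theta_{a+1}g_{k-1}^{-1}\theta_{a+2}\cdots g_1^{-1}\theta_u$ is invertible on $W_u\otimes B_a$. Now absorb the $g_i^{-1}$ into the $\theta$'s.
\end{proof}

Let $A=\kk[x_1,\dots,x_n]$. Let $\Phi$ and $\Phi'$ be the functors of Construction~\ref{con:phi} for $A$ and $A[w]$, with $w$ the last variable. Let $F=\bigoplus_j\Phi'(\FF_{\bullet,j})$ be the resulting Laplace complex of type $(D;Z)$ over $A[w]$. We call the degree in $w$ the \textbf{weight}. If $M$ has size $\ell$, then the weight $\alpha$ part of $\Phi'(M)$ is
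\[
(A_1^{\otimes(\ell-\alpha)}\otimes w^{\otimes\alpha})\otimes_{\cH_{\ell-\alpha}\otimes\cH_\alpha}M .
\]
The center of $\aH_\alpha$ acts on it, naturally in $M$. The generalized eigenspaces, which we call \textbf{blocks}, are indexed by the multisets formed by the last $\alpha$ letters of words.

Write $|Y|$ for the sum of the entries of $Y$. By (H4) and Pieri's rule,
\[
F_i=\bigoplus_YF_i^Y,\qquad F_i^Y=\Phi(L(D\setminus d_i;Y))\otimes A[w](-d_i),
\]
where $Y$ runs over the sets with $z_{r-1}<y_r\le z_r$ for all $r$. The generators of $F_i^Y$ have weight $|Z|-|Y|$. Let $F^{Y,a}$ be the part of $F^Y$ in which the coefficients from $A[w]$ lie in $w^aA$. We order the $Y$ termwise.

\begin{lemma}\label{lem:filtration}
Fix a degree $j$ and a weight $\alpha$. The sum of the $F^Y$ over any upward closed set of $Y$'s is, in this degree and weight, a subcomplex stable under the center of $\aH_\alpha$. Each subquotient $(F^{Y,a})_j$ lies in a single block. Two of them lie in the same block exactly when their multisets $Y\uplus\{j-a\}$ agree.
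\end{lemma}

\begin{proof}
Taking sums and intersections, it suffices to treat the set $\{Y:y_r>c\}$, where $z_{r-1}<c<z_r$. For a module $M$ of size $\ell$, let $M^k$ be the span of the generalized eigenspaces of the words whose last $k$ letters differ from $c$. It is stable under $\aH_{\ell-k}\otimes\aH_k$, and it shrinks as $k$ grows. For a shuffle $x$, let $k(x)$ count the positions of $M$ sent to the last $\alpha$ places, and put
\[
\mathcal G=\bigoplus_xT_x\otimes(M^{k(x)}\boxtimes M')\subseteq M\times M'.
\]

We claim that $\mathcal G$ is a submodule of the restriction that splits off the last $\alpha$ places. It is generated over the two finite Hecke algebras by the spaces $T_{x_k}\otimes(M^k\boxtimes M')$, where $x_k$ is the shortest shuffle with $k(x_k)=k$. Now $x_k$ fixes the first $\ell-k$ positions. So the $X_i$ carry this space into the sum of the $T_x\otimes(M^k\boxtimes M')$ over shuffles $x$ that fix those positions. Such $x$ have $k(x)\le k$, and the claim follows. By (H2), every word of $(M\times M')/\mathcal G$ has $c$ among its last $\alpha$ letters. Hence any map $M''\to M\times M'$ sends $(M'')^\alpha$ into $\mathcal G$.

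Take $M=L_i$ and $M'=[d_i,j)$. The operator $T_{x_k}$ moves $k$ copies of $w$ to the left, up to a power of $q$. Also, the words of $L(Y;Z)$ avoid $c$ exactly when $y_r>c$. So the image of $\mathcal G$ in the weight $\alpha$ part of $\Phi'(M)\otimes\Phi'(M')$ is that part of $\bigoplus_{y_r>c}(F_i^Y)_j$. This proves stability under the center. Applying the last sentence of the previous paragraph to $\iota_i$, in every weight, shows that the differential sends the generators of $\bigoplus_{y_r>c}F_i^Y$ into $\bigoplus_{y_r>c}F_{i-1}^Y$. So this sum is a subcomplex.

By (H2), the block of $(F^{Y,a})_j$ is the multiset union of the integer intervals $[y_r,z_r)$ and $[j-a,j)$. Their right endpoints are fixed, so this union determines, and is determined by, the multiset of left endpoints.
\end{proof}

\begin{proposition}\label{prop:insertion}
Let $Q$ be Cohen--Macaulay with linear system of parameters $x_1,\dots,x_n$. Suppose that $B=Q/(x_1,\dots,x_n)$ has top degree $s$ and satisfies (LM). Then $Q^{(g)}$ has Laplace complexes for every $g>s$.
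\end{proposition}

\begin{proof}
Let $D,Z\subset g\ZZ$. For $u\in\{0,\dots,s\}^K$, the set $Z-u$ is one of the $Y$ above. By Lemma~\ref{lem:filtration}, the differential of $F$ maps $F^{Z-u}$ to the $F^{Z-u'}$ with $u'\le u$. Its components have the form $\varphi_{u',u}w^{|u|-|u'|}$, with $\varphi_{u',u}$ a matrix over $A$. Take $W_u$ and $\theta$ from Lemma~\ref{lem:lefschetz}, and lift the entries of $\theta$ to $Q_1$. Define
\begin{gather*}
G_i=\bigoplus_u\Phi(L(D\setminus d_i;Z-u))\otimes W_{u_1}\otimes\dots\otimes W_{u_K}\otimes Q(-d_i),\\
\partial=\sum_{u'\le u}\varphi_{u',u}\,\theta_{(1)}^{u_1-u_1'}\cdots\theta_{(K)}^{u_K-u_K'},
\end{gather*}
where $\theta_{(r)}$ acts on the $r$th factor $W$ and on $Q$. These operators commute, so $\partial^2=0$ follows from the same identity in $F$. We have $\dim Q_j=\sum_ab_a\dim A_{j-a}$. By multilinearity of determinants, $G_i$ therefore has rank $t^K\Delta(D\setminus d_i;Z)$, the minor being taken for $Q$. It remains to show, for $j\in g\ZZ$, that $\HH_i(G)_j=0$ unless $z_i<j<z_{i+1}$.

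Filter $Q$ by the submodules $A\cdot Q_{\le a}$, and filter $G$ by $a+|u|$. The associated graded complex is given by the same construction for $A\otimes B$. So we may assume that $Q=A\otimes B$.

Suppose first that $z_i<j<z_{i+1}$. Filtering by $|u|$ gives subquotients that are sums of copies of $(F^{Z-u,a})_j$, with $a\le s$. Since $g>s$, we have $z_i<j-a\le j<z_{i+1}-u_{i+1}$ (omit the last term if $i=K$). So no other pair $(Y',a')$ has the same multiset $Y'\uplus\{j-a'\}$: it would require $j-a'=z_{i+1}-u_{i+1}>j$. By Lemma~\ref{lem:filtration}, $(F^{Z-u,a})_j$ is isomorphic to a whole block of the degree $j$ part of $F$. Its homology thus lies in position $i$.

Now suppose that $j=z_r$. Filter by $\sum_{r'\ne r}u_{r'}$, so that only $\theta_{(r)}$ remains. By Lemma~\ref{lem:lefschetz}, $\bigoplus_{v,a}W_v\otimes B_a$ is a direct sum of $\theta$-strings whose basis vectors have bidegrees
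\[
(v,a),\ (v-1,a+1),\ \dots,\ (a,v).
\]
Accordingly, each subquotient is a direct sum of complexes $C$, one for each string and each basis vector of the other factors $W$. Such a $C$ is the subquotient of $F$, in degree $j$ and a single weight, formed by the $(F^{Z-u,a'})_j$ for which $(u_r,a')$ runs through the string and the other $u_{r'}$ are fixed. The only piece sharing a block with one of these is obtained by exchanging $u_r$ and $a'$, and it also belongs to $C$. By Lemma~\ref{lem:filtration}, $C$ is isomorphic to a sum of whole blocks of the degree $j$ part of $F$. Since $j\in Z$, it is exact.
\end{proof}

The \textbf{shadow} of a set of monomials, in a given higher degree, is the set of their nonzero multiples of that degree. We use two facts about monomials in $\kk[x_1,\dots,x_p]/(x_1^{e_1},\dots,x_p^{e_p})$. First, passing to a shadow in a nonzero degree piece does not decrease density \cite{And,Har}. Second, when $e_1=\dots=e_p$, lexicographic initial segments have the smallest shadows, and these shadows are again initial segments \cite{CL}.

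\begin{proposition}\label{prop:ci}
Every Artinian complete intersection $B$ satisfies (LM).
\end{proposition}

\begin{proof}
Write $B=\kk[y_1,\dots,y_p]/(f_1,\dots,f_p)$ with $\deg f_i=e_i$, and let $B'=\kk[x_1,\dots,x_p]/(x_i^{e_i})$. Their common Hilbert function is a convolution of log-concave sequences, so it is log-concave. By \cite{HUB}, the complete intersection $\kk[x,y]/(f_i(y)-x_i^{e_i})$ has a graded Ulrich module. Such a module is free and generated in degree $0$ over both $\kk[x]$ and $\kk[y]$. Its quotient $P$ by $(f_1,\dots,f_p)$ has the same property over $B'$ and $B$. Passing to initial monomials shows that multiplication by $B_1'$ does not decrease density in $P$. For $E\subseteq B_a$, apply this to $EP_0$, using $B_1'EP_0=EP_1=(B_1E)P_0$.
\end{proof}

For general domains we need a strict inequality for shadows. Put $\Lambda=A/(x_1^m,\dots,x_n^m)$. Let $f_k$ be the density function of a sum of $k$ independent uniform variables on $[0,1]$. It is log-concave and positive on $(0,k)$. For $k\ge2$ it is continuous, and $(k-1)!f_k(1),\dots,(k-1)!f_k(k-1)$ are the Eulerian numbers, which are strictly log-concave. For $n\ge2$ we have $\dim\Lambda_j=f_n(j/m)m^{n-1}+O(m^{n-2})$, uniformly in $j$.

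\begin{lemma}\label{lem:cube}
Let $1\le a\le n-2$ and $j=am+O(1)$. There is $\varepsilon>0$ such that, for $m\gg0$, a set of monomials of density $\delta$ in $\Lambda_j$ has shadow of density at least $\delta+\varepsilon\min(\delta,1-\delta)$ in $\Lambda_{j+m}$.
\end{lemma}

\begin{proof}
We may assume that the set is a nonempty initial segment. Let $t_0$ be the least exponent of $x_1$ occurring in it. Let $\chi(t)$ be the fraction of the monomials of degree $j$ and $x_1$-exponent $t$ that it contains, with $\chi(t)=1$ for $t>t_0$ and $\chi(t)=0$ for $t<t_0$. The shadow contains at least the fraction $\chi(t)$ for each $t$; for $t=t_0$, use the first fact above in $n-1$ variables. Let $p(t)$ and $p'(t)$ be the distributions of the $x_1$-exponent in degrees $j$ and $j+m$. The gain in density is at least
\[
\sum_t\chi(t)(p'(t)-p(t))=\sum_t(1-\chi(t))(p(t)-p'(t)).
\]
As functions of $\xi=t/m\in[0,1]$, the quantities $mp$ and $mp'$ converge uniformly to the probability densities
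\[
P(\xi)=f_{n-1}(a-\xi)/f_n(a),\qquad P'(\xi)=f_{n-1}(a+1-\xi)/f_n(a+1).
\]
By log-concavity $P'/P$ is nondecreasing, and by strict log-concavity at $a$ it is not constant. So $P'(0)<P(0)$, $P'(1)>P(1)$, and $\int_\xi^1(P'-P)>0$ for $0<\xi<1$. If $t_0/m$ is near $1$, the left sum is at least $\varepsilon\delta$. If it is near $0$, the right sum is at least $\varepsilon(1-\delta)$. In the remaining range the gain is bounded below by a positive constant.
\end{proof}

\begin{proposition}\label{prop:domain}
Let $Q$ be a Cohen--Macaulay domain of dimension $n\ge2$, and let $X=\Proj Q$. Suppose that $\omega_X$ is globally generated or has no sections. Let $x_1,\dots,x_n$ be general linear forms. For $m\gg0$, the ring $B=Q^{(m)}/(x_1^m,\dots,x_n^m)$ has top degree at most $n$ and satisfies (LM).
\end{proposition}

\begin{proof}
Put $\bar Q=Q/(x_1^m,\dots,x_n^m)$, so that $B_a=\bar Q_{am}$. Let $\omega$ be the canonical module of $Q$ and let $e$ be the multiplicity of $Q$. Then
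\[
\bar Q\cong\bigoplus_{l=1}^e\Lambda(-c_l),\qquad \bar Q_j^*\cong\bigl(\omega/(x_1^m,\dots,x_n^m)\omega\bigr)_{nm-j},
\]
with the $c_l$ independent of $m$. So for $m\gg0$ we have $B_a=0$ for $a>n$ and $b_n=\dim\omega_0=h^0(\omega_X)$. For $0<a<n$ we have $b_a\sim ef_n(a)m^{n-1}$. Log-concavity follows. The density condition is trivial for $a=0$.

\emph{The case $a=n-1$, with $b_n>0$.} Taking annihilators, we must show that for $0\ne E\subseteq\omega_0$, the density of $EQ_m$ in $\omega_m/(x_1^m,\dots,x_n^m)\omega_0$ is at least that of $E$. If $E=\omega_0$, this density is $1$ by global generation. Otherwise it is at least $(\dim Q_m-nb_n)/\dim\omega_m$, since $\omega$ is torsion free. This tends to $1$, so it eventually exceeds $1-1/b_n$.

From now on $1\le a\le n-2$, and $E\subseteq B_a$ has density $\delta$.

\emph{The case $\min(\delta,1-\delta)\le1/3e$.} Pass to initial monomials in $\bigoplus_l\Lambda(-c_l)$. In degrees $am$ and $(a+1)m$, each summand accounts for a fraction $1/e+o(1)$ of the whole. So the densities of the $e$ resulting sets of monomials are either all at most $1/2$ or all at least $1/2$. In the first case, Lemma~\ref{lem:cube} shows that $EA_m$ has density at least $(1+\varepsilon-o(1))\delta$. In the second, it has density at least $1-(1-\varepsilon+o(1))(1-\delta)$. Both bounds are at least $\delta$.

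\emph{The case $\min(\delta,1-\delta)>1/3e$.} By Bertini's theorem, $C=Q/(x_3,\dots,x_n)$ is a domain. Put $T=C/(x_1^m,x_2^m)$ and $\Gamma=\kk[x_1,x_2]/(x_1^m,x_2^m)$. Then $\dim T_j=e\dim\Gamma_j+O(1)$, and $x_1$ has a kernel of dimension at most $e$ in each degree of $T$. We claim that for $0\ne E'\subseteq T_j$ and $j'\ge j$,
\begin{equation}\label{eq:curve}
\dim E'T_{j'-j}\ge\min\bigl\{\dim T_{j'},\ \dim E'+e(\min(j',m)-\min(j,m))\bigr\}-O(1),
\end{equation}
with a constant depending only on $C$.

Recall Hopf's lemma: over an algebraically closed field, a bilinear map without zero divisors on spaces of dimensions $k,k'>0$ spans a space of dimension at least $k+k'-1$. In degrees below $m$ we have $T=C$, so Hopf's lemma and $\dim C_k\ge ek-O(1)$ give \eqref{eq:curve}. A bounded number of further steps costs $O(1)$, using multiplication by $x_1$. Finally, for $j\ge m+O(1)$ we have $T_j^*=(\omega_C)_{2m-j}$. If $E''=E'T_{j'-j}$ is not all of $T_{j'}$, apply Hopf's lemma to $(E'')^\perp C_{j'-j}\subseteq(E')^\perp$. Since $\dim T_j-\dim T_{j'}\le e(j'-j)$, this gives $\dim E''\ge\dim E'-O(1)$. Combining the three ranges proves \eqref{eq:curve}.

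Order the nonzero monomials $x^\alpha$ of $\Lambda$ in $x_3,\dots,x_n$ lexicographically. They filter $\bar Q$ with quotients $x^\alpha T$. Let $E_\alpha\subseteq T_{am-|\alpha|}$ be the spaces of leading coefficients of $E$. Those of $EB_1$ satisfy
\[
(EB_1)_\beta\supseteq E_\alpha T_{m-|\beta|+|\alpha|}\qquad\text{whenever }x^\alpha\mid x^\beta.
\]
Form a set $S$ of monomials in $\Lambda_{am}$ by taking, for each $\alpha$, the multiples by $x^\alpha$ of the initial segment of $\Gamma_{am-|\alpha|}$ of size $\min(\lfloor\dim E_\alpha/e\rfloor,\dim\Gamma_{am-|\alpha|})$. Then $e|S|=\dim E+O(m^{n-2})$.

A nonempty initial segment of size $v$ in $\Gamma_j$ has shadow in $\Gamma_{j'}$ of size
\[
\min\{\dim\Gamma_{j'},\ v+\min(j',m-1)-\min(j,m-1)\},
\]
and such shadows are nested. Let $S'$ be the shadow of $S$ in $\Lambda_{(a+1)m}$. Applying \eqref{eq:curve} for each $\beta$ gives $\dim EB_1\ge e|S'|-O(m^{n-2})$. By Lemma~\ref{lem:cube}, the density of $EB_1$ is at least $\delta+\varepsilon/3e-o(1)$, which exceeds $\delta$.
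\end{proof}

\section{Main result}

The field $\kk$ is again arbitrary.

\begin{theorem}\label{thm:main}
Let $R$ be one of the following rings.
\begin{enumerate}
\item $Q^{(g)}$ for any $g\ge1$, where $Q$ is a tensor product of Cohen--Macaulay rings of minimal multiplicity, modulo a regular sequence of linear forms.
\item $Q^{(g)}$, where $Q$ is a complete intersection of forms of degrees $e_1,\dots,e_p$ and $g>\sum_i(e_i-1)$.
\item $Q^{(mg)}$, where $Q$ is Cohen--Macaulay and geometrically integral of dimension $n\ge2$, the canonical sheaf of $\Proj Q$ is globally generated or has no sections, $g>n$, and $m$ exceeds a bound depending only on $Q$.
\end{enumerate}
Then $R$ has Laplace complexes, and the following statements hold for every $N$.
\begin{enumerate}
\item[(1)] The extremal rays of $\BB^{\le N}(R)$ are spanned by the tables $\pi(\bd)$ with $\bd$ admissible. Each contains the truncated Betti table of a finite length module with a pure resolution.
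\item[(2)] Every element of $\BB^{\le N}(R)$ is a sum $\sum_kc_k\pi(\bd^k)$ of nonzero terms, with rational $c_k>0$ and $\bd^1<\bd^2<\cdots$. If proportional neighbors are merged, the terms are unique.
\end{enumerate}
Consequently, the Betti tables of finite length modules with pure resolutions generate a subcone of $\BB(R)$ that is dense for entrywise convergence.
\end{theorem}

Family (a) contains $S/(I_1+\dots+I_p)$ whenever $S$ is a polynomial ring, each $S/I_i$ is Cohen--Macaulay of minimal multiplicity, and the codimensions add. Indeed, this ring is the quotient of $\bigotimes_iS/I_i$ by the equations of the diagonal. In particular, (a) contains all complete intersections of quadrics.

We prove the theorem after one more lemma, which derives the inequalities from Laplace complexes with $D$ an interval. Say that a table \textbf{lies beyond} $\bd$ if its nonzero entries are in positions $(i,j)$ with $i\le K$ and $j\ge d_i$.

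\begin{lemma}\label{lem:inequality}
Suppose that $R$ has Laplace complexes. Let $\bd$ be a degree sequence and let $0\le\sigma\le\tau<K$. Put $Y=\{d_\sigma,\dots,d_K\}\setminus\{d_\tau,d_{\tau+1}\}$, and
\[
p(j)=\Delta(Y\cup j;Z_{K-\sigma})\quad(j\notin Y),\qquad p(j)=0\quad(j\in Y).
\]
Assume that $\sigma=0$, or that $p(j)=0$ for all $j<d_{\tau+1}$. Let $\rho$ be obtained from an element of $\BB^{\le N}(R)$ by subtracting a linear combination of tables $\pi(\bd')$ with $\bd'\le\bd$. If $\rho$ lies beyond $\bd$, then
\begin{equation}\label{eq:ineq}
\rho_{\tau+1,d_{\tau+1}}\,p(d_{\tau+1})\le\sum_{d_\tau\le j<d_{\tau+1}}\rho_{\tau,j}\,p(j).
\end{equation}
\end{lemma}

\begin{proof}
Take a Laplace complex of type $(-Z_{K-\sigma};-Y)$ and lower its homological degrees by $K-1$. The resulting complex $E$ lies in homological degrees at most $0$. Its homology in internal degree $-j$ has dimension $tp(j)$ and lies in homological degree $-\nu(j)$, where
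\[
\nu(j)=\sigma+\#\{y\in Y:y<j\}.
\]
Give the position $(i,j)$ the \textbf{level} $l=i-\nu(j)$. Call it \textbf{counted} if $l\ge2$, or $l=1$ and $j\le d_{\tau+1}$, or $l=0$ and $j<d_{\tau+1}$. Define
\[
\psi(\beta)=\sum_{(i,j)\text{ counted}}(-1)^l\beta_{i,j}\,p(j).
\]
Only entries with $j\le N$ occur, since $p(j)=0$ for $j>N$.

Let $G$ be the minimal free resolution of a module $M$. The complex $(G\otimes_RE)_0$ is finite dimensional and quasi-isomorphic to $(M\otimes_RE)_0$. So it has no homology in positive degrees. Filter it by the degrees of the generators of $G$. By minimality, position $(i,j)$ contributes $t\beta_{i,j}(M)p(j)$ dimensions to the first page of the spectral sequence, in homological degree $l$. The differentials cancel dimensions in pairs, one at level $l+1$ and degree $j'$, and one at level $l$ and degree $j<j'$. Each such pair contributes nonnegatively to $\psi$. The surviving dimensions have level at most $0$, so they also contribute nonnegatively. Hence $\psi\ge0$ on $\BB^{\le N}(R)$.

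Next let $\bd'\le\bd$. We check that every position $(i,j)=(i,d_i')$ with $p(j)\ne0$ is counted. If $i<\sigma$, then $p(j)=0$ by assumption. If $\sigma\le i\le\tau$, then $l\ge0$ and $j<d_{\tau+1}$. If $i=\tau+1$, then $l\ge1$ and $j\le d_{\tau+1}$. If $i>\tau+1$, then $l\ge2$. So, if $\pi(\bd')\ne0$, the number $\psi(\pi(\bd'))$ is a multiple of the Euler characteristic of $(M\otimes_RE)_0$, where $M$ is the module that Proposition~\ref{prop:pure}(c) attaches to $\bd'$. This complex is zero, because $M$ vanishes in the degrees $Z_{K-\sigma}$. Thus $\psi(\pi(\bd'))=0$, and so $\psi(\rho)\ge0$.

Finally, consider a position with $i\le K$, $j\ge d_i$ and $j\notin Y$. If $i<\tau$, then $l<0$. If $i=\tau$, then $l\le0$. If $i>\tau$, then $l\le1$. So the counted ones are exactly those appearing in \eqref{eq:ineq}, and that inequality is the statement $\psi(\rho)\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
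We use Lemma~\ref{lem:transfer}(b) to enlarge the field. Laplace complexes then exist by Proposition~\ref{prop:familyA} and Lemma~\ref{lem:transfer}(a) in case (a), by Propositions~\ref{prop:insertion} and~\ref{prop:ci} in case (b), and by Propositions~\ref{prop:insertion} and~\ref{prop:domain} in case (c). The rest of the proof uses nothing else about $R$. Let $n$ and $s$ be the invariants of $R$ from \S\ref{sec:pure}.

\emph{Existence in (2).} Let $\beta\in\BB^{\le N}(R)$. We move up a chain of degree sequences $\bd$, keeping a nonnegative remainder $\rho$ that lies beyond $\bd$. We also keep the condition that $K\le n$ or $\gamma_{n+1}\le s$. Start with $\rho=\beta$ and $\bd=(r,r+1,\dots,N)$, for $r\ll0$. If $s=0$, then $R$ is a polynomial ring, and we start instead with $(r,\dots,r+n)$, so that $K\le n$ throughout.

At each step we find an index $i$ with $d_i+1\notin\bd$, and make $\rho_{i,d_i}$ zero by subtracting a nonnegative multiple of $\pi(\bd)$. We then raise $d_i$ by one, deleting it if it exceeds $N$. There are two cases.

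Suppose that $K\le n$ or $\gamma_{n+1}<s$. By Proposition~\ref{prop:pure}, $\pi_i(\bd)>0$ exactly for $i\le k$, where $k=K$ if $\bd$ is admissible and $k=n$ otherwise. In the latter case $\gamma_n>\gamma_{n+1}$. So in both cases $d_k+1\notin\bd$. Let $i\le k$ be the largest index minimizing the ratio $\rho_{i,d_i}/\pi_i(\bd)$. If $i<k$ and $d_{i+1}=d_i+1$, then Lemma~\ref{lem:inequality}, with $\sigma=0$ and $\tau=i$, gives
\[
\rho_{i+1,d_{i+1}}\,\pi_i(\bd)\le\rho_{i,d_i}\,\pi_{i+1}(\bd),
\]
contradicting the choice of $i$. So $d_i+1\notin\bd$. Subtract the minimal ratio times $\pi(\bd)$. Raising $d_i$ increases $\gamma_{n+1}$ by at most one, so our condition persists.

Suppose instead that $K>n$ and $\gamma_{n+1}=s\ge1$. Let $i\ge n+1$ be the largest index with $\gamma_i=s$. Then $d_i+1\notin\bd$ and $d_i<N$. Take $\tau=i-1$ and $\sigma=i-n-1$. For $j\le d_i$ with $j\notin Y$, let $u$ be the $(n+1)$st smallest element of $Y\cup j$. Then $u\le d_i$, with equality only if $j=d_i$. Exactly $s+d_i-u$ integers of $(u,N]$ are missing from $Y\cup j$. By Proposition~\ref{prop:pure}(a), $p(d_i)>0$ and $p(j)=0$ for $j<d_i$. So Lemma~\ref{lem:inequality} gives $\rho_{i,d_i}=0$. We raise $d_i$ without subtracting anything, and $\gamma_{n+1}$ does not increase.

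After finitely many steps $\bd$ is empty, and then $\rho=0$.

\emph{Uniqueness in (2).} Given a decomposition of $\beta\ne0$, let $d_i$ be the least degree occurring in column $i$ of $\beta$. If $\bd^1$ is admissible, then $\bd=\bd^1$. Otherwise $\bd\ge\bd^1$ and the two agree through position $n$, so $\bd$ either ends there or is not admissible. By Proposition~\ref{prop:pure}(b), the first term therefore lies on the ray of $\pi(\bd)$ if $\bd$ is admissible, and on that of $\pi(d_0,\dots,d_n)$ otherwise. This ray depends only on the support of $\beta$.

Suppose that two merged decompositions give $\beta=c\pi+\rho=c'\pi+\rho'$, with first terms $c\pi$ and $c'\pi$, and $c<c'$. Then $\rho$ has the same support as $\beta$. Its first term is thus proportional to $\pi$, which is excluded. So the first terms agree, and we conclude by induction.

\emph{Proof of (1).} By (2) and Proposition~\ref{prop:pure}, the admissible tables lie in the cone, generate it, and are realized as claimed. Suppose that one of them is a positive combination of tables $\beta^{\le N}(M_k)$. Each of these is supported on the positions $(i,d_i)$. The left side of \eqref{eq:HK}, evaluated on $\beta^{\le N}(M_k)$, equals $\dim(M_k)_z\ge0$. A positive combination of these numbers is zero, so they all vanish. Hence each $\beta^{\le N}(M_k)$ is proportional to $\pi(\bd)$, and the ray is extremal.

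Density follows by letting $N\to\infty$.
\end{proof}

\begin{remark}
The existence proof uses only the inequalities $\beta_{i,j}\ge0$ and $\psi\ge0$. These therefore define $\BB^{\le N}(R)$ among the tables with finite support. The coefficients of $\psi$ record the homology of linear complexes that play the role of the supernatural bundles of \cite{ES}. For truncated cones, this gives an interpretation of the kind requested in \cite[\S6, Question~2]{KS}.
\end{remark}

\begin{remark}\label{rem:sharp}
The hypothesis on $\omega_X$ in (c) cannot be weakened. Suppose that $\omega_X$ has sections but is not globally generated. Let $R=Q^{(m)}$ with $m\gg0$, and let $B$ be as in Proposition~\ref{prop:domain}, after extending the field. Then $s=n$. Since $\omega_0Q_m\ne\omega_m$, the ring $B$ has a nonzero socle element $b$ of degree $n-1$.

For $N=2n$, the sequence $\bd=(0,1,\dots,n+1)$ is admissible. Suppose that a minimal resolution $G$ had truncated table supported exactly on the positions $(i,d_i)$. Then $b$ times a generator of $G_{n+1}$ would be a cycle of $G\otimes_RB$ of degree $2n$ that is not a boundary. This is impossible, because $B$ has projective dimension $n$. By Proposition~\ref{prop:pure}, $R$ does not have Laplace complexes.
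\end{remark}

\section{An example}\label{sec:example}

Let $R=\kk[x,y,z]^{(3)}$. Its Hilbert series is $(1+7t+t^2)/(1-t)^3$, so $n=3$, $s=2$, and $(h_j)=(1,10,28,55,\dots)$. The Betti numbers of $\kk$ are $1,10,72,495,3393,23256,\dots$.

For $N=5$, the sequence $(0,1,2,3,4)$ is admissible. The module $M$ of Proposition~\ref{prop:pure} lies in degrees $0$ and $1$, and has no Betti numbers in degree $5$. So $\dim M_0:\dim M_1=3393:23256=377:2584$, and $\beta(M)$ is a multiple of
\begin{verbatim}
         0     1     2    3   4   5    6     7
   0:  377  1186  1304  567  81   .    .     .
   1:    .     .     .    .   .  81  567  3888 ...
\end{verbatim}
This pure resolution changes rows after it has already reached a maximal Cohen--Macaulay syzygy. That does not happen over a rational normal curve.

To illustrate the decomposition, let $M=\kk[x^3]$ be the coordinate ring of a point. Its resolution is linear, with Betti numbers $1,9,63,432,\dots$. Take $N=3$ and list the entries $\beta_{i,i}$. The relevant pure tables are
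\[
\pi(0,1,2,3)=(1,10,72,495),\quad\pi(0,1,2)=(72,225,234),\quad\pi(0,1)=(28,55),\quad\pi(0)=(1).
\]
The algorithm in the proof of Theorem~\ref{thm:main} gives
\[
55\,\beta^{\le3}(M)=48\,\pi(0,1,2,3)+\tfrac1{26}\,\pi(0,1,2)+\tfrac3{26}\,\pi(0,1)+\pi(0).
\]

\section{Questions}

\begin{enumerate}
\item[1.] Our argument in case (c) needs the Veronese degree to factor as $mg$. Does the theorem hold for every sufficiently large degree?

\item[2.] A ring with Laplace complexes is Koszul, and the numerator of its Hilbert series has only real roots. For high Veronese subrings the latter property is due to F.~Brenti and V.~Welker \cite{BW}. Do Segre products and Grassmannians have Laplace complexes in their minimal embeddings?

\item[3.] Theorem~\ref{thm:main} determines the closure of $\BB(R)$, but not the cone itself. Which limits of pure tables are multiples of Betti tables of modules?
\end{enumerate}

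\begin{thebibliography}{BBEG}

\bibitem[ASW]{ASW} M.~Aissen, I.~J. Schoenberg, A.~M. Whitney, \emph{On the generating functions of totally positive sequences I}, J. Analyse Math. 2 (1952).

\bibitem[AJK]{AJK} H.~Ananthnarayan, O.~Javadekar, R.~Kumar, \emph{Purity of extremal rays of Betti cones}, arXiv:2607.06394.

\bibitem[AK]{AK} H.~Ananthnarayan, R.~Kumar, \emph{Extremal rays of Betti cones}, J. Algebra Appl. 19 (2020).

\bibitem[And]{And} I.~Anderson, \emph{Combinatorics of finite sets}, Oxford University Press, 1987.

\bibitem[BR]{BR} A.~Berele, A.~Regev, \emph{Hook Young diagrams with applications to combinatorics and to representations of Lie superalgebras}, Adv. Math. 64 (1987).

\bibitem[BBEG]{BBEG} C.~Berkesch, J.~Burke, D.~Erman, C.~Gibbons, \emph{The cone of Betti diagrams over a hypersurface ring of low embedding dimension}, J. Pure Appl. Algebra 216 (2012).

\bibitem[BS1]{BS1} M.~Boij, J.~S\"oderberg, \emph{Graded Betti numbers of Cohen--Macaulay modules and the multiplicity conjecture}, J. Lond. Math. Soc. 78 (2008).

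\bibitem[BS2]{BS2} M.~Boij, J.~S\"oderberg, \emph{Betti numbers of graded modules and the multiplicity conjecture in the non-Cohen--Macaulay case}, Algebra Number Theory 6 (2012).

\bibitem[BW]{BW} F.~Brenti, V.~Welker, \emph{The Veronese construction for formal power series and graded algebras}, Adv. in Appl. Math. 42 (2009).

\bibitem[CL]{CL} G.~F. Clements, B.~Lindstr\"om, \emph{A generalization of a combinatorial theorem of Macaulay}, J. Combin. Theory 7 (1969).

\bibitem[EE]{EE} D.~Eisenbud, D.~Erman, \emph{Categorified duality in Boij--S\"oderberg theory and invariants of free complexes}, J. Eur. Math. Soc. 19 (2017).

\bibitem[EFW]{EFW} D.~Eisenbud, G.~Fl\o ystad, J.~Weyman, \emph{The existence of equivariant pure free resolutions}, Ann. Inst. Fourier 61 (2011).

\bibitem[ES]{ES} D.~Eisenbud, F.-O. Schreyer, \emph{Betti numbers of graded modules and cohomology of vector bundles}, J. Amer. Math. Soc. 22 (2009).

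\bibitem[GS]{GS} I.~Gheorghita, S.~V Sam, \emph{The cone of Betti tables over three non-collinear points in the plane}, arXiv:1501.00207.

\bibitem[Gib]{Gib} C.~Gibbons, \emph{Decompositions of Betti diagrams}, Ph.D. thesis, University of Nebraska--Lincoln, 2013.

\bibitem[GV]{GV} I.~Grojnowski, M.~Vazirani, \emph{Strong multiplicity one theorems for affine Hecke algebras of type A}, Transform. Groups 6 (2001).

\bibitem[Gur]{Gur} D.~I. Gurevich, \emph{Algebraic aspects of the quantum Yang--Baxter equation}, Leningrad Math. J. 2 (1991).

\bibitem[Har]{Har} L.~H. Harper, \emph{The morphology of partially ordered sets}, J. Combin. Theory Ser. A 17 (1974).

\bibitem[HUB]{HUB} J.~Herzog, B.~Ulrich, J.~Backelin, \emph{Linear maximal Cohen--Macaulay modules over strict complete intersections}, J. Pure Appl. Algebra 71 (1991).

\bibitem[IQS]{IQS} G.~Ivanyos, Y.~Qiao, K.~V. Subrahmanyam, \emph{Non-commutative Edmonds' problem and matrix semi-invariants}, Comput. Complexity 26 (2017).

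\bibitem[IMW]{IMW} S.~B. Iyengar, L.~Ma, M.~E. Walker, \emph{Lim Ulrich sequences and Boij--S\"oderberg cones}, arXiv:2209.03498.

\bibitem[Kle]{Kle} A.~Kleshchev, \emph{Linear and projective representations of symmetric groups}, Cambridge University Press, 2005.

\bibitem[KS]{KS} M.~Kummini, S.~V Sam, \emph{The cone of Betti tables over a rational normal curve}, arXiv:1301.7005.

\bibitem[LM]{LM} E.~Lapid, A.~M\'inguez, \emph{On a determinantal formula of Tadi\'c}, Amer. J. Math. 136 (2014).

\bibitem[OR]{OR} R.~Orellana, A.~Ram, \emph{Affine braids, Markov traces and the category $\mathcal O$}, arXiv:math/0401317.

\bibitem[Ram]{Ram} A.~Ram, \emph{Skew shape representations are irreducible}, Contemp. Math. 325 (2003).

\bibitem[SV]{SV} S.~V Sam, K.~VandeBogert, \emph{From total positivity to pure free resolutions}, arXiv:2408.10408.

\bibitem[Zel]{Zel} A.~V. Zelevinsky, \emph{Resolvents, dual pairs, and character formulas}, Funct. Anal. Appl. 21 (1987).

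\end{thebibliography}

\end{document}
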